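\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sh}{\mathsf{h}}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Prescribed blowup rates for the mass-critical NLS]{Blowup at prescribed rates just above the minimal mass for the focusing mass-critical NLS in dimensions three and higher}
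\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq 3$. We construct solutions to $iu_t+\Delta u=-|u|^{\frac4d}u$ that have mass arbitrarily close to that of the ground state $Q$ and concentrate one copy of $Q$ at a prescribed rate. For every $\nu>\frac d{d-2}$ there is a solution of finite energy and variance with $\|\nabla u(t)\|_2=(1+o(1))\|\nabla Q\|_2|t-T|^{-\nu}$. For every $\alpha>0$ there is a forward-global $H^1_x$ solution with $\|\nabla u(t)\|_2=(1+o(1))\|\nabla Q\|_2\,t^{\alpha}$. Thus the rigidity that holds at the minimal mass is lost immediately above it, and no power bounds the blowup rate near the ground state. The soliton is steered by small wave packets, which graze its tail and exchange mass with it through a four-wave resonance. No spectral hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the focusing mass-critical nonlinear Schr\"odinger equation
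\begin{equation}\label{nls}
iu_t+\Delta u=-|u|^{\frac 4d}u
\end{equation}
on $\R^d$, with $d\geq3$. Its flow conserves the mass and the energy,
$$
M(u):=\int_{\R^d}|u|^2\,dx,\qquad E(u):=\int_{\R^d}\tfrac12|\nabla u|^2-\tfrac d{2(d+2)}|u|^{\frac{2(d+2)}d}\,dx,
$$
and the mass is unchanged by the symmetry $u(t,x)\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$. We recall what is known about singularity formation before stating our results.

\begin{defn}[Solution]
A \emph{solution} on an interval $I$ is a function that belongs to $C^0_tL^2_x\cap L^{2(d+2)/d}_{t,x}$ on compact subintervals of $I$ and satisfies the integral form of \eqref{nls}. It \emph{blows up} at an endpoint of $I$ if its $L^{2(d+2)/d}_{t,x}$ norm diverges there.
\end{defn}

For the local theory see \cite{caz}. Solutions with data in $H^1_x$, or in $\Sigma:=\{f\in H^1_x:\,|x|f\in L^2_x\}$, are continuous curves in these spaces. They depend continuously on the data in $H^1_x$, and they persist as long as $\|\nabla u(t)\|_2$ stays bounded.

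Let $Q$ be the ground state, the positive radial decaying solution to $\Delta Q+Q^{1+4/d}=Q$; it is unique by \cite{kwong}. All solutions with $M(u)<M(Q)$ are global and scatter \cite{ktv,kvz,dodson}. At the mass $M(Q)$ two solutions fail to do so, namely the solitary wave and its pseudo-conformal image,
\begin{equation}\label{two}
e^{it}Q(x)\qquad\text{and}\qquad |t|^{-\frac d2}e^{i\frac{|x|^2-4}{4t}}Q\bigl(\tfrac xt\bigr).
\end{equation}
The first has a fixed spatial scale, and the second has scale $|t|$. Work of Merle and of Killip, Li, Visan, and Zhang shows that nothing else happens at this mass.

\begin{thm}[Rigidity at the minimal mass, \cite{merle93,klvz}]\label{T:rigid}
Let $d\geq4$. A spherically symmetric $H^1_x$ solution with $M(u)=M(Q)$ that blows up, in finite or infinite time, agrees with one of the solutions \eqref{two} up to symmetries.
\end{thm}

Dodson \cite{dodson2} has since proved this for general $L^2_x$ data when $2\leq d\leq15$.

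One would like to know how much of this rigidity survives when the mass is slightly larger. The main information comes from the work of Merle and Rapha\"el, which followed a construction of Perelman \cite{perelman}. It assumes a spectral property, which has been checked with numerical assistance for $2\le d\leq10$ in \cite{fmr,yrz}.

\begin{thm}[Dichotomy of rates, \cite{mr05,mr06,raphael}]\label{T:MR}
Assume the spectral property, and let $u$ be an $H^1_x$ solution with $M(u)-M(Q)$ sufficiently small that blows up at a finite time $T$. Then, as $t\to T$, either
$$
\|\nabla u(t)\|_2\sim\Bigl(\frac{\log|\log|T-t||}{|T-t|}\Bigr)^{\frac12}\qquad\text{or}\qquad\|\nabla u(t)\|_2\gtrsim\frac1{|T-t|}.
$$
\end{thm}

The second alternative is only a lower bound. It is attained by \eqref{two} and by the solutions of Bourgain and Wang \cite{bw,mrs}. Whether a solution near the ground state can blow up \emph{faster} is a long-standing question, as is its pseudo-conformal counterpart: can the kinetic energy of a global solution tend to infinity? See the introductions to \cite{mar-rap,mar-nau}.

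The closest earlier result is that of Martel and Rapha\"el \cite{mar-rap}. They use two or more strongly interacting bubbles, and so a mass of at least $2M(Q)$, to improve on each of the rates in \eqref{two} by one logarithm. Continua of blowup rates are known for other critical equations, for example in \cite{kst,op,mmr}. For \eqref{nls} at arbitrary mass, Kwak and Kwon \cite{kk} have recently excluded self-similar blowup, and Zhang \cite{zhang} has shown that $H^1_x$ solutions concentrate at finitely many points. Neither result bounds the rate from above.

We answer both questions in every dimension $d\geq3$, and we show that the rate can be chosen almost at will.

\begin{defn}[Admissible scale]
Let $\lambda(t)$ be smooth and positive for small $t>0$, and set $\nu(t):=t\lambda'(t)/\lambda(t)$. We call $\lambda$ \emph{admissible} if, as $t\searrow0$,
$$
1<\nu_*:=\liminf\nu(t)\leq\limsup\nu(t)<\infty\qquad\text{and}\qquad |t\partial_t\nu|+|(t\partial_t)^2\nu|\to0 .
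$$
\end{defn}

The basic examples are $t^\nu|\log t|^\sigma$ with $\nu>1$ and $\sigma\in\R$. We write
$$
Q_{\rho,\theta,x_*}(x):=e^{i\theta}\rho^{-\frac d2}Q\bigl(\tfrac{x-x_*}\rho\bigr).
$$
It is convenient to let the singularity form as $t\searrow0$; the solution $\bar u(T-t)$ then blows up forward in time.

\begin{thm}[Finite-time blowup at a prescribed rate]\label{T:main}
Let $d\geq3$, let $\eta>0$, and let $\lambda$ be admissible with $\nu_*>\frac d{d-2}$. Then there are $t_0>0$, a solution $u\in C((0,t_0];\Sigma)$ to \eqref{nls} with
$$
M(Q)<M(u)<M(Q)+\eta,
$$
a function $u^*\in H^1_x$, and parameters $\rho(t),\theta(t),x_*(t)$ such that, as $t\searrow0$,
\begin{equation}\label{E:main}
\bigl\|u(t)-Q_{\rho(t),\theta(t),x_*(t)}-u^*\bigr\|_{H^1_x}\to0,\qquad\frac{\rho(t)}{\lambda(t)}\to1,\qquad\frac{x_*(t)}{\lambda(t)}\to0 .
\end{equation}
In particular, $\|\nabla u(t)\|_2=(1+o(1))\|\nabla Q\|_2/\lambda(t)$.

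For an arbitrary admissible $\lambda$, the same holds with $\Sigma$ and $H^1_x$ replaced by $H^\gamma_x$, whenever $0\le\gamma<1$ and $\gamma<\frac d{d+2}(2-\frac1{\nu_*})$.
\end{thm}

\begin{thm}[Infinite-time blowup at a prescribed rate]\label{T:infinite}
Let $d\geq3$, let $\eta>0$, and let $\lambda$ be admissible. Then there are a solution $u\in C([T_0,\infty);H^1_x)$ to \eqref{nls} with $M(Q)<M(u)<M(Q)+\eta$, a function $u_+\in H^1_x$, and parameters such that, as $t\to\infty$,
$$
\bigl\|u(t)-Q_{\rho(t),\theta(t),x_*(t)}-e^{it\Delta}u_+\bigr\|_{H^1_x}\to0\quad\text{and}\quad\rho(t)=(1+o(1))\,t\lambda(1/t).
$$
In particular, for every $\alpha>0$ one can have $\|\nabla u(t)\|_2=(1+o(1))\|\nabla Q\|_2\,t^\alpha$.
\end{thm}

\begin{rem}
Theorem~\ref{T:main} gives every rate $|T-t|^{-\nu}$ with $\nu>\frac d{d-2}$. In high dimensions this is nearly the whole range left open by the second alternative of Theorem~\ref{T:MR}. The choice $\lambda(t)=t^{\nu+\sin\log\log(1/t)}$, with $\nu$ large, gives solutions that have no blowup exponent at all.
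\end{rem}

\begin{rem}
Our solutions are not spherically symmetric. We do not know whether the number $\frac d{d-2}$ is optimal in the energy space, and the method says nothing about $d\leq2$.
\end{rem}

\subsection{Outline of the proof}
We use two classical tools. The first is the virial identity $\partial_{tt}\int|x|^2|u|^2\,dx=16E(u)$. The second is Weinstein's inequality.

\begin{prop}[Sharp Gagliardo--Nirenberg inequality, \cite{w83}]\label{P:GN}
For $f\in H^1_x$,
$$
E(f)\geq\tfrac12\Bigl[1-\bigl(\tfrac{M(f)}{M(Q)}\bigr)^{\frac2d}\Bigr]\|\nabla f\|_2^2 .
$$
\end{prop}

Together they suggest that a bubble of scale $\lambda$, whose mass falls short of $M(Q)$ by a small amount $m$, obeys $\lambda^3\lambda''=\mathrm{const}\cdot m$. To follow a given $\lambda(t)$, the bubble must therefore have a deficit $m\sim b^2$, where $b:=\lambda^2/t$. As this varies in time, the bubble has to trade mass with radiation.

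We supply the radiation as a sequence of \emph{pulses}. Each pulse consists of three high-frequency wave packets with wave vectors $k_1\perp k_2$ and $k_3=k_1+k_2$. They meet at a point in the tail of the soliton and travel tangentially to it. Since $d\geq3$, all three can avoid the bulk of the soliton, so they propagate as free waves and we need no scattering theory for the linearized equation. The frequencies $0,k_1,k_3,k_2$ form a rectangle. Hence the packets are in resonance with the soliton, and they add or remove mass according to their phase.

Suppose the tail and the packets have size about $q$ in the units of the soliton. Then the mass exchanged is about $q^{2+4/d}$, so we need $q\approx b^{d/(d+2)}$. The kinetic energy of the pulse is about $q^2/\lambda^2$. For $\lambda=t^\nu$ this is a positive power of $t$ precisely when $\nu>\frac d{d-2}$. All other effects of the pulse on the bubble have size $q^{1+4/d}\ll b$, which is negligible.

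At the blowup time the pulses are very far from the origin and carry kinetic energy but almost no mass. Ruling out such waves is the central step in the proof of Theorem~\ref{T:rigid} in \cite{klvz}. Just above the minimal mass they can be present, and they dictate the rate.

Section~\ref{S:prelim} contains the variational estimates and the construction of a single packet. In Section~\ref{S:pulses} we compute the effect of the pulses on the mass, energy, and variance of the bubble. In Section~\ref{S:proof} we show that these quantities alone determine its scale. There we also match the phases of the pulses to the unknown phase of the soliton, using Brouwer's theorem.

Several ingredients come from elsewhere. Solving from the singular time and passing to a limit goes back to Merle \cite{merle90}; for its combination with a topological argument see \cite{cmm}. Applying Proposition~\ref{P:GN} after multiplying by a phase is an idea of Banica \cite{banica}. Resonant rectangles are the basic mechanism in \cite{ckstt}, and radiation that is flat at the blowup point is used in \cite{bw}. Faou and Rapha\"el \cite{fr} and Chabert \cite{chabert} drive the scale of a bubble by a small resonant forcing. Their forcing is an external potential, whereas ours is part of the solution.

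\section{Preliminaries}\label{S:prelim}

\subsection{Some notation}
The symbols $X\lsm Y$ and $X=O(Y)$ mean that $|X|$ is at most a constant multiple of $Y$, and $X\sim Y$ means $X\lsm Y\lsm X$. We set $\langle x\rangle:=(1+|x|^2)^{1/2}$, $\langle f,g\rangle:=\Re\int f\bar g\,dx$, and
$$
\|f\|_{H^1_\lambda}:=\|f\|_2+\lambda\|\nabla f\|_2 .
$$
Fix a smooth radial $\varphi$ that equals $1$ on $\{|x|\leq1\}$ and vanishes on $\{|x|\geq2\}$.

Let $p:=\frac4d$, $F(z):=|z|^pz$, and $\Phi(z):=\frac{|z|^{p+2}}{p+2}$. The real-linear derivative $F'(z)$ is symmetric, and we write $\cN(z,v):=F(z+v)-F(z)-F'(z)v$. Only $d=3$ has $p>1$. To treat all dimensions together, let $\iota:=1$ if $d=3$ and $\iota:=0$ otherwise. Then
\begin{align}
|F(z+v)-F(z)|&\lsm(|z|^p+|v|^p)|v|,\label{F1}\\
|F(z+v)-F(z)-F(v)|&\lsm|z|^p|v|+\iota|z||v|^p,\label{F2}\\
|\cN(z,v)|&\lsm|v|^{1+p}+\iota|z|^{p-1}|v|^2.\label{F3}
\end{align}

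For $f\in\Sigma$ we define
$$
m(f):=M(Q)-M(f),\qquad\rho(f):=\frac{\|\nabla Q\|_2}{\|\nabla f\|_2},
$$
$$
V(f):=\int|x|^2|f|^2\,dx,\qquad P(f):=\Im\int\bar f\,x\cdot\nabla f\,dx .
$$
We put $V_Q:=V(Q)$ and $\Lambda:=x\cdot\nabla+\frac d2$. Recall that $E(Q)=0$, that $\|\nabla Q\|_2^2=\frac d2M(Q)$, and that $Q$ is radially decreasing with $|\nabla Q|\lsm Q\lsm e^{-|x|}$.

\subsection{Variational estimates}
The first lemma bounds the scale of a function from below in terms of its mass deficit.

\begin{lem}\label{L:casimir}
If $0\neq f\in\Sigma$ and $m(f)\geq0$, then
$$
2E(f)V(f)-P(f)^2\geq m(f)\Bigl(\frac{V(f)}{\rho(f)^2}-\frac{P(f)^2}{\|\nabla Q\|_2^2}\Bigr).
$$
\end{lem}

\begin{proof}
The function $g:=e^{-iP|x|^2/2V}f$ has $\|\nabla g\|_2^2=\|\nabla f\|_2^2-P^2/V$ and $E(g)=E(f)-P^2/2V$. Since $1-(1-x)^{2/d}\geq\frac2dx$ on $[0,1]$, Proposition~\ref{P:GN} gives $E(g)\geq\frac12m\|\nabla g\|_2^2/\|\nabla Q\|_2^2$. Now multiply by $2V$.
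\end{proof}

The second lemma is the well-known quantitative stability of the ground state.

\begin{lem}\label{L:stab}
Let $0\neq f\in H^1_x$ and $\rho=\rho(f)$. If $\delta:=|m(f)|+\rho^2|E(f)|$ is small enough, then $\|f-Q_{\rho,\theta,x_*}\|_{H^1_\rho}\lsm\delta^{1/2}$ for some $\theta$ and $x_*$.
\end{lem}

\begin{proof}
Rescale so that $\rho=1$. As $\delta\to0$, the $H^1_x$ distance from $f$ to the functions $Q_{1,\theta,x_*}$ tends to zero; see \cite{w86,hk}. By the implicit function theorem, after a translation, a phase rotation, and a dilation by a factor near $1$, we have $f=Q+\eps$ with $\eps$ small and orthogonal to $iQ$, $\nabla Q$, and $\Lambda Q$.

Let $L$ be the Hessian of $E+\frac12M$ at $Q$. By \cite{w85,kwong}, for such $\eps$ we have $\langle L\eps,\eps\rangle\geq c\|\eps\|_{H^1}^2-c^{-1}\langle\eps,Q\rangle^2$. On the other hand, $|\langle\eps,Q\rangle|\lsm\delta+\|\eps\|_2^2$ and
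$$
\tfrac12\langle L\eps,\eps\rangle+o(\|\eps\|_{H^1}^2)=E(Q+\eps)-\tfrac12m(Q+\eps)\lsm\delta.
$$
Thus $\|\eps\|_{H^1}\lsm\delta^{1/2}$. Comparing gradient norms shows that the dilation factor is $1+O(\delta^{1/2})$, so it can be undone.
\end{proof}

\subsection{Conservation laws in the presence of radiation}
Let $u\in C(I;\Sigma)$ be a solution, and let $Z$ be a smooth function on $I\times\R^d$ supported in a fixed ball. We call $v:=u-Z$ the \emph{core}. It satisfies
\begin{equation}\label{core}
iv_t+\Delta v+F(v)=G:=G_0(Z,v)-\cR,
\end{equation}
where
$$
G_0(Z,v):=F(v)+F(Z)-F(v+Z)\qquad\text{and}\qquad\cR:=iZ_t+\Delta Z+F(Z).
$$
As $F$ has little smoothness, we avoid differentiating $G_0$. To this end we use the modified energy $H:=E(v)-\cI(Z,v)$, where
$$
\cI(Z,v):=\int\Phi(Z+v)-\Phi(Z)-\Phi(v)-\Re\bigl(F(Z)\bar v\bigr)\,dx .
$$
Integrating \eqref{F2} along the segment from $0$ to $v$ gives
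\begin{equation}\label{Ibound}
|\cI(Z,v)|\lsm\int|Z|^p|v|^2+\iota|Z||v|^{1+p}\,dx .
\end{equation}

\begin{lem}\label{L:laws}
With $M,E,P,V$ evaluated at $v(t)$, we have
\begin{gather*}
M'=2\langle iv,G\rangle,\qquad V'=4P+2\langle i|x|^2v,G\rangle,\qquad P'=4E+2\langle\Lambda v,G\rangle,\\
H'=-\langle\cN(Z,v),Z_t\rangle-\langle\Delta v+F(v+Z)-F(Z),i\cR\rangle .
\end{gather*}
\end{lem}

\begin{proof}
The first line consists of the mass and virial identities for \eqref{core}, whose forcing term lies in $L^2_x$ and has compact support.

For the second line, note that $H=E(u)-E(Z)+\langle W,v\rangle$, where $W:=\Delta Z+F(Z)=\cR-iZ_t$. Put $B:=\Delta v+F(v+Z)-F(Z)$, so that $v_t=iB+i\cR$. Since $E(u)$ is constant and $F'(Z)$ is symmetric,
$$
H'=\langle W,Z_t\rangle+\langle Z_t,B-\cN(Z,v)\rangle+\langle W,iB+i\cR\rangle=-\langle\cN(Z,v),Z_t\rangle-\langle B,i\cR\rangle .
$$
These pairings make sense because $W\in C^0_tH^1_x\cap C^1_tL^2_x$.
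\end{proof}

\subsection{A wave packet}
Let $g_0(\xi):=\exp(-1/(1-|\xi|^2))$ for $|\xi|<1$, extended by zero. Let $\phi$ be the real Schwartz function whose unitary Fourier transform is $g_0$. We need a compactly supported approximate solution that is close to $\alpha e^{i\tau\Delta}\phi$ and whose error vanishes to high order at a given early time $-\tau_0$.

\begin{lem}\label{L:packet}
Let $N\geq2$, $R\geq1$, $\tau_0\geq4R$, and let $\alpha\in\C$ with $|\alpha|\leq1$. There is a smooth function $\Psi(\tau,Y)$ on $[-\tau_0,\infty)\times\R^d$, depending continuously on $\alpha$, with the following properties. The implicit constants depend only on $d$ and $N$.

\noindent{\rm(i)} $\Psi(\tau)$ is supported in $\{|Y|\leq6(R+|\tau|)\}$, and
$$
\|\Psi\|_{H^1}+\|(Y+2i\tau\nabla)\Psi\|_2+\langle\tau\rangle^{\frac d2}\bigl\||\Psi|+|\nabla\Psi|+|\Psi_\tau|\bigr\|_\infty\lsm|\alpha| .
$$
Moreover, $\Psi(-\tau_0)\neq0$ if $\alpha\neq0$.

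\noindent{\rm(ii)} For $\tau\geq-R$ we have $\Psi=\alpha\psi$, where $\psi:=\varphi\bigl(Y/(3\sqrt{R^2+\tau^2})\bigr)e^{i\tau\Delta}\phi$. For all $\tau$, $\|(i\partial_\tau+\Delta)\psi\|_{H^1}\lsm R^{-N}\langle\tau\rangle^{-2}$.

\noindent{\rm(iii)} The error $\mathcal E:=i\Psi_\tau+\Delta\Psi+F(\Psi)$ obeys
\begin{alignat*}{2}
\|\mathcal E(\tau)\|_{H^1}&\lsm|\alpha|\langle\tau\rangle^{-2}R\,\bigl(|\alpha|^p+\tau_0^{-1}+R^{-N}\bigr)&\qquad&\text{for all }\tau\geq-\tau_0,\\
\|\mathcal E(\tau)\|_{H^1}&\lsm|\alpha|\langle\tau\rangle^{-2}\bigl(|\tau|^{-1}-\tau_0^{-1}\bigr)^N&&\text{for }\tau\leq-2R .
\end{alignat*}
\end{lem}

\begin{proof}
By non-stationary phase, $e^{i\tau\Delta}\phi$ and its derivatives decay faster than any power of $|Y|$ on $\{|Y|\geq3\sqrt{R^2+\tau^2}\}$. So $\psi$ satisfies (ii), and $\alpha\psi$ satisfies the bounds in (i).

For $\tau<0$ put $\sigma:=-\frac1{4\tau}$ and $\sigma_0:=\frac1{4\tau_0}$, and define
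$$
(\cT g)(\tau,Y):=(2i\tau)^{-\frac d2}e^{\frac{i|Y|^2}{4\tau}}g\bigl(\sigma,\tfrac Y{2\tau}\bigr).
$$
This map preserves the $L^2$ norm, and $\cT(e^{i\sigma\Delta}g_0)=e^{i\tau\Delta}\phi$. It also satisfies $\nabla\cT g=\cT(i\xi g+\frac1{2\tau}\nabla g)$, $(Y+2i\tau\nabla)\cT g=i\cT\nabla g$, and
$$
(i\partial_\tau+\Delta)\cT g+F(\cT g)=\tfrac1{4\tau^2}\cT\bigl[ig_\sigma+\Delta g+F(g)\bigr].
$$

We take $g:=\alpha g_0(1+h)$ with $h=\sum_{j=1}^N(\sigma-\sigma_0)^jh_j(\xi)$. On the unit ball,
\begin{equation}\label{taylor}
ig_\sigma+\Delta g+F(g)=\alpha g_0\bigl[ih_\sigma+g_0^{-1}\Delta\bigl(g_0(1+h)\bigr)+|\alpha|^pg_0^pF(1+h)\bigr].
\end{equation}
Let $\chi:=1-|\xi|^2$, and let $\mathcal P$ be the algebra of smooth functions on the open unit ball each of whose derivatives is bounded by a negative power of $\chi$. It contains $g_0^p$ and $\nabla g_0/g_0$. As $F$ is smooth near $1$, we can choose $h_1,\dots,h_N$ recursively so that the bracket in \eqref{taylor} vanishes to order $N$ at $\sigma=\sigma_0$. The $h_j$ are polynomials in $|\alpha|^p$ with coefficients in $\mathcal P$. In particular $g(\sigma)\in C_c^\infty$, with support in the closed unit ball.

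Choose $\ell\ge1$ with $|h_j|\lsm\chi^{-\ell}$ for all $j$, and let $0\leq\sigma-\sigma_0\leq1$. Where $(\sigma-\sigma_0)\chi^{-\ell}$ is small, we have $|h|\leq\frac12$. There Taylor's theorem bounds \eqref{taylor} and its gradient by $|\alpha|(\sigma-\sigma_0)^Ng_0$ times a negative power of $\chi$. Elsewhere $\chi^\ell\lsm\sigma-\sigma_0$. There each term of \eqref{taylor}, and its gradient, is $O(|\alpha|\chi^{\ell N})$, because $g_0$ vanishes to infinite order at the boundary. In both regions we obtain the bound $O(|\alpha|(\sigma-\sigma_0)^N)$. So $\cT g$ satisfies the second estimate in (iii) for $\tau\leq-R$, and it satisfies (i) there as well.

If $|\alpha|^p$ is replaced by $0$ in the $h_j$, then $g_0(1+h)$ becomes the Taylor polynomial of $e^{i(\sigma-\sigma_0)\Delta}g_0$. Consequently, for $-2R\leq\tau\leq-R$,
$$
\|\cT g-\alpha\psi\|_{H^1}\lsm|\alpha|\bigl(|\alpha|^p+\tau_0^{-1}+R^{-N}\bigr).
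$$
Let $\Psi$ equal $\cT g$ for $\tau\leq-2R$ and $\alpha\psi$ for $\tau\geq-R$, and interpolate between the two with a smooth function of $\tau/R$. The first estimate in (iii) follows from the last display, from (ii), and from the bound $\|F(f)\|_{H^1}\lsm\|f\|_\infty^p\|f\|_{H^1}$, since $pd/2=2$.
\end{proof}

\section{Exchange of mass between the soliton and the pulses}\label{S:pulses}

\subsection{The pulses}
Fix an admissible $\lambda$ and numbers $1<\nu_-<\nu_*$ and $\nu_+>\limsup\nu(t)$. For small $t$ we have $t^{\nu_+}\leq\lambda\leq t^{\nu_-}$ and $\lambda(2t)\sim\lambda(t)$, and $\lambda/t^{\nu_-}$ is increasing. With a large number $a$, define the following functions of $t$:
\begin{equation}\label{params}
n:=t^{-\frac1a},\qquad b:=\frac{\lambda^2}t,\qquad q:=\bigl(n^{16d+15}b^2\bigr)^{\frac1{p+2}},\qquad\beta:=n^{11d}b .
\end{equation}
Note that $b\leq\lambda\leq t$, and that $b^{\frac d{d+2}}\leq q\leq n^Cb^{\frac d{d+2}}$.

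The constants are chosen in the following order. The letter $C$ always denotes an exponent that depends \emph{only on $d$}. We first take $a$ so large that the finitely many inequalities of the form $n^Ct^c\leq n^{-10}$ met below are true; here $c>0$ never depends on $a$. In particular,
\begin{equation}\label{gain}
\beta\leq q,\qquad n^Cq^{1+p}\leq n^{-10}b,\qquad n^Cq^{1+p}\beta\leq n^{-10}b^2 .
\end{equation}
Next we fix $N\geq8a\nu_+$, so that $t^N\leq n^{-N}\leq b^4$. Implicit constants may depend on $d$, $\lambda$, $a$, and $N$. Last, we choose a large integer $n_0$ and work on $0\le t\leq t_{n_0}$, where $t_k:=k^{-a}$.

We write $\lambda_k,b_k,q_k$ for the values at $t_k$. Since $b/t$ is increasing, for each of the finitely many $c>0$ that occur we have, for $a$ large,
\begin{equation}\label{sums}
\sum_{k:\,t_k\leq2t}k^Cb_k^c\lsm n^Cb^c\qquad\text{and}\qquad\sum_{k>n_0}k^Cb_k^c\lsm1 .
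\end{equation}

The pulse with index $k>n_0$ has width, frequency, and amplitude
$$
w:=k^{-3},\qquad K:=k^{10d+3},\qquad A:=k^{-d-3}q_k ,
$$
all measured in units of the soliton. These are arranged so that
\begin{equation}\label{calib}
q_k^{p-1}A^3w^{d+1}K^{-1}=b_k^2 .
\end{equation}
Its packets meet at the point $y_k:=(0,\dots,0,L_k)$, where $L_k>0$ is defined by $Q(y_k)=q_k$. Thus $L_k\lsm\log k$. Let $\omega_1,\omega_2$ be the unit vectors in the $(x_1,x_2)$-plane with polar angles $\frac1k\pm\frac\pi4$, and let $\omega_3:=\omega_1+\omega_2$. All three are orthogonal to $y_k$.

Given a \emph{control} $\zeta_k\in\C$ with $|\zeta_k|\leq1$, let $\Psi_1,\Psi_2,\Psi_3$ be given by Lemma~\ref{L:packet} with $R=k$, $\tau_0=t_k/(w\lambda_k)^2$, and
$$
\alpha=w^{\frac d2}A,\qquad w^{\frac d2}A,\qquad w^{\frac d2}A\zeta_k,
$$
respectively. In the variables $s=(t-t_k)/\lambda_k^2$ and $y=x/\lambda_k$, the pulse is
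\begin{equation}\label{pulse}
Z_k(t,x):=(w\lambda_k)^{-\frac d2}\sum_{j=1}^3e^{iK\omega_j\cdot(y-y_k)-iK^2|\omega_j|^2s}\,\Psi_j\Bigl(\frac s{w^2},\frac{y-y_k-2Ks\,\omega_j}w\Bigr).
\end{equation}
Each summand is the image of $\Psi_j$ under symmetries of \eqref{nls}. The pulse is defined for $t\geq0$. It passes the soliton during the \emph{window}
$$
W_k:=(t_k^-,t_k^+),\qquad t_k^\pm:=t_k\pm k^{-5}\lambda_k^2,
$$
which corresponds to $|\tau|<R$ in Lemma~\ref{L:packet}. The windows are disjoint. We put
$$
\cR_k:=i\partial_tZ_k+\Delta Z_k+F(Z_k)\qquad\text{and}\qquad D_k(t):=\lambda_k+\frac{|t-t_k|}{\lambda_k}.
$$

\begin{lem}[Properties of the pulses]\label{L:pulse}
For $0\le t\leq t_{n_0}$ the following hold.

\noindent{\rm(i)} $Z_k(t)$ is supported in $\{|x|\leq k^CD_k\}$, and
\begin{gather*}
|Z_k|\lsm q_kD_k^{-\frac d2},\qquad|\partial_tZ_k|\lsm k^C\lambda_k^{-2}q_kD_k^{-\frac d2},\\
\|Z_k\|_{H^1_{\lambda_k}}+\tfrac{\lambda_k}{t_k}\|(x+2it\nabla)Z_k\|_2\lsm k^Cq_k .
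\end{gather*}

\noindent{\rm(ii)} $\|\cR_k\|_{H^1_{\lambda_k}}\lsm k^Cq_k^{1+p}D_k^{-2}$. If $t\leq t_k/2$, then also $\|\cR_k\|_{H^1_{\lambda_k}}\lsm k^Cq_kt^N$.

\noindent{\rm(iii)} If $0<t\notin W_k$, then $Z_k(t)$ is supported in $\{|x|>n(t)\lambda(t)\}$. If $t\in W_k$, then in the variable $y$ its support has measure $O(1)$ and lies in $\{L_k-1\leq|y|\leq K\}$.

\noindent{\rm(iv)} At each time, the supports of distinct pulses are disjoint.
\end{lem}

\begin{proof}
We begin with the supports. During $W_k$, the $j$th packet lies within $12k^{-2}$ of $y_k+2Ks\omega_j$. This proves the second half of (iii). Outside $W_k$ it lies within $12|s|/w$ of that point, and $|s|\geq k^{-5}$. Hence its support is contained in
\begin{equation}\label{cone}
\bigl\{x:\ |x|\geq K|t-t_k|/\lambda_k\ \text{ and }\ \angle(x,\R\omega_j)\leq k^{-10}\bigr\}.
\end{equation}
If $t/2\leq t_k\leq2t$, this gives $|x|\geq k^{10d-2}\lambda_k>n\lambda$. Otherwise it gives $|x|\geq t_k/2\lambda_k\geq\frac12>n\lambda$. This completes the proof of (iii).

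The lines $\R\omega_j$ belonging to indices $k<l$ make angles of at least $\frac12k^{-2}$ with one another. So the cones \eqref{cone} are pairwise disjoint, as are the three cones belonging to one pulse. This proves (iv) for pulses outside their windows. If $t\in W_k$ and $l\neq k$, then $|t-t_l|/\lambda_l\gtrsim1/k$. Thus $Z_l$ lives in $|x|\gtrsim1/k$, while $Z_k$ lives in $|x|\leq k^{10d+3-a}$. This proves (iv).

Part (i) follows from Lemma~\ref{L:packet}(i). For the last bound, note that $x+2i(t-t_k)\nabla$ acts on a packet in \eqref{pulse} as $\lambda_ky_k+w\lambda_k(Y+2i\tau\nabla)$ acts on $\Psi_j$.

Outside $W_k$ the three packets have disjoint supports, so (ii) follows from Lemma~\ref{L:packet}(iii). Here we use $\tau_0^{-1}+R^{-N}\lsm b_k\leq q_k^p$. We also use that, for $t\leq t_k/2$,
$$
|\tau|^{-1}-\tau_0^{-1}=\frac{(w\lambda_k)^2\,t}{t_k(t_k-t)}\leq2t\qquad\text{and}\qquad D_k\geq\tfrac12 .
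$$
Inside $W_k$ we estimate $F(Z_k)$ directly and use Lemma~\ref{L:packet}(ii).
\end{proof}

For the rest of this section, $Z=\sum_{n_0<k\leq n_1}Z_k$ is a finite sum with arbitrary controls, $u$ is a solution in $\Sigma$, and $v=u-Z$. All estimates are uniform in $n_0$, $n_1$, and the controls.

By Lemma~\ref{L:pulse}(iv), the expressions in Lemma~\ref{L:laws} split into contributions from the individual pulses:
$$
G=\sum G_k,\qquad M'=\sum\sm_k,\qquad H'=\sum\sh_k,\qquad E(v)-H=\sum\cI(Z_k,v).
$$
Here $G_k$, $\sm_k$, and $\sh_k$ are obtained by writing $Z_k,\cR_k$ in place of $Z,\cR$. We measure $G$ in the time-dependent norm
$$
\|f\|_X:=\bigl\|\langle\lambda x/t\rangle f\bigr\|_2 .
$$

\begin{defn}[Trapped]\label{D:trapped}
The core is \emph{trapped} at time $t$ if, with $\rho=\rho(v(t))$,
$$
|\rho/\lambda-1|\leq n^{-\frac12},\qquad V(v(t))\leq2V_Q\lambda^2,\qquad\|v(t)-Q_{\rho,\theta,x_*}\|_{H^1_\lambda}\leq\beta
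$$
for some $\theta\in\R$ and some $|x_*|\leq\lambda$.
\end{defn}

\subsection{Distant pulses}
Outside its window, a pulse has no appreciable effect on the core.

\begin{prop}\label{P:far}
Suppose $v$ is trapped on an interval $I\subset[t/2,t]$. Then
\begin{gather*}
\sum_k\int_{I\setminus W_k}\bigl(|\sm_k|+\lambda^2|\sh_k|+b\|G_k\|_X\bigr)\,dt'\lsm n^{-10}b^2,\\
\sum_{k:\,t'\notin W_k}\lambda^2|\cI(Z_k,v)(t')|\lsm n^{-10}b^2\quad\text{for each }t'\in I .
\end{gather*}
\end{prop}

\begin{proof}
The quantities $n,\lambda,b,q,\beta$ vary by bounded factors on $I$, so we evaluate them at $t$. It suffices to prove the bound $n^Cb^2t^{1/d}$. We will use
\begin{equation}\label{gain2}
q^p\leq n^Ct^{\frac1d},\qquad q^{1+p}\leq n^Cbt^{\frac1d},\qquad\beta^{1+\min\{p,1\}}q+\iota\beta^{\frac73}\leq n^Cb^2t^{\frac1d},
\end{equation}
all of which follow from \eqref{params} and $b\leq t$.

By Lemma~\ref{L:pulse}(iii), we may replace $v$ by $\tilde v:=v-\varphi(2x/n\lambda)Q_{\rho,\theta,x_*}$ in every term. Since $v$ is trapped, $\|\tilde v\|_{H^1_\lambda}+\|\tilde v\|_X\lsm\beta$. By Sobolev embedding,
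$$
\|\tilde v\|_r\lsm\beta\lambda^{\frac dr-\frac d2}\qquad\text{for }2\leq r\leq\tfrac{2d}{d-2}.
$$
Let $\kappa_k:=1+\lambda/\lambda_k$. Because $\lambda/t$ is increasing, $\langle\lambda x/t\rangle\lsm k^C\kappa_k$ on the support of $Z_k$. Also $D_k\gtrsim\lambda$, whence $\lambda^2\|Z_k\|_\infty^p\lsm1$. From \eqref{F1}--\eqref{F3} and Lemma~\ref{L:pulse}(i) we now obtain
\begin{align*}
\|G_k\|_X&\lsm k^C\Bigl[\beta q_k^pD_k^{-2}+\iota\beta^{\frac43}\kappa_kq_k\lambda^{-\frac12}D_k^{-\frac32}+\kappa_k\|\cR_k\|_{H^1_{\lambda_k}}\Bigr],\\
|\sm_k|&\lsm\beta\|G_k\|_X,\\
\lambda^2|\sh_k|&\lsm k^C\frac{\lambda^2}{\lambda_k^2}\,q_k\Bigl[\beta^{1+\min\{p,1\}}D_k^{-2}+\iota\beta^{\frac73}\lambda^{-\frac12}D_k^{-\frac32}\Bigr]+\beta\kappa_k\|\cR_k\|_{H^1_{\lambda_k}} .
\end{align*}
In the last line, when $d\geq4$, we paired $|\tilde v|^{1+p}$ with $\partial_tZ_k$ by H\"older's inequality and used $\|\partial_tZ_k\|_{2/(1-p)}\lsm k^C\lambda_k^{-2}q_kD_k^{-2}$.

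It remains to integrate and sum. For $r\in\{\frac32,2\}$,
$$
J_r(k):=\lambda^{r-2}\int_{t/2}^tD_k^{-r}\,dt'\lsm
\begin{cases}
b^{r-1}(\lambda_k/\lambda)^r&\text{if }t_k<t/4,\\
1&\text{if }t/4\leq t_k\leq2t,\\
\lambda^{r-2}\,t\,(\lambda_k/t_k)^r&\text{if }t_k>2t .
\end{cases}
$$
Together with \eqref{sums} and Lemma~\ref{L:pulse}(ii), this yields
\begin{gather*}
\sum_kk^Cq_k^pJ_2(k)\lsm n^Cq^p+t,\qquad\sum_kk^C\frac{\lambda^2}{\lambda_k^2}q_kJ_2(k)\lsm n^Cq,\\
\sum_kk^C\kappa_k\int_{t/2}^t\|\cR_k\|_{H^1_{\lambda_k}}\,dt'\lsm n^Cq^{1+p}+t^N .
\end{gather*}
When $d=3$ we have $q_k\lambda_k^{-1/2}\leq k^Cb_k^{1/10}$, and therefore also
$$
\sum_kk^C\frac{\lambda^2}{\lambda_k^2}q_kJ_{3/2}(k)\lsm n^C,\qquad\sum_kk^C\kappa_kq_kJ_{3/2}(k)\lsm n^C+t\lambda^{-\frac12}.
$$
The first claim follows from these bounds, \eqref{gain2}, and the inequality $b^{1/3}(1+t\lambda^{-1/2})\lsm t^{1/3}$.

For the second claim, observe that $\lambda^{d/2}\|Z_k\|_\infty\lsm q_k$ for all $k$, and that $\lambda^{d/2}\|Z_k\|_\infty\lsm q_k\lambda^{d/2}$ when $t_k>2t$. So \eqref{Ibound} bounds the sum by $\beta^2(n^Cq^p+\lambda^2)+\iota\beta^{7/3}$, which is acceptable.
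\end{proof}

\subsection{The encounter}
We now follow the core through a window $W_n$; in this subsection $n$ is an integer. At the start of the window we record the scale of the core and the value of its tail:
\begin{equation}\label{record}
\rho_n:=\rho(v(t_n^-)),\qquad z_n:=\frac{\lambda_n^{d/2}}{q_n}\cdot\bigl(\text{mean of $v(t_n^-)$ over }\{|x/\lambda_n-y_n|\leq n^{-3}\}\bigr).
\end{equation}

\begin{prop}\label{P:window}
There is a constant $\Gamma=\Gamma(d)>0$ with the following property. Suppose $v$ is trapped on $[t_n^-,t]$, where $t\leq t_n^+$, and let $[\,\cdot\,]$ denote the increment over this interval. Then $|z_n|\sim1$ and
\begin{equation}\label{crude}
\int_{t_n^-}^t\|G\|_X\,dt'\lsm n^{-10}b_n,\quad|[\rho]|\lsm\beta\lambda_n,\quad|[M]|+\lambda_n^2|[E]|\lsm q_n^{2+p}.
\end{equation}
If $t=t_n^+$, then moreover
\begin{align}
[M]&=\Gamma b_n^2\,|z_n|^{p-2}\Im(z_n\zeta_n)+O(n^{-2}b_n^2),\label{dM}\\
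[H]&=-\tfrac12\rho_n^{-2}[M]+O(n^{-10}b_n^2\lambda_n^{-2}).\label{dH}
\end{align}
\end{prop}

\begin{proof}
We use the variables $s$ and $y$, so that $\lambda_n=1$, and we drop the subscript from $b_n$ and $q_n$. The window has length less than $1$. The pulses with $k\neq n$ contribute only the errors described in Proposition~\ref{P:far}.

Let $Q_*$ be a profile provided by Definition~\ref{D:trapped} at the initial time $s_-:=-n^{-5}$. Then
$$
S(s):=e^{i(s-s_-)/\rho_n^2}Q_*
$$
is an exact solution to \eqref{nls}. Since $L_n\lsm\log n$ and $|\nabla Q|\lsm Q$, every profile allowed by Definition~\ref{D:trapped} has modulus $\sim q$ at $y_n$ and $\lsm q$ on the support of $Z_n$. The difference $v(s_-)-Q_*$ contributes $O(\beta n^{3d/2})=O(n^{-10}q)$ to the mean in \eqref{record}. Therefore $|z_n|\sim1$, and
\begin{equation}\label{frozen}
S(s,y)=qz_n\bigl(1+O(n^{-2})\bigr)\quad\text{whenever }|s|\leq n^{-5}\text{ and }|y-y_n|\lsm n^{-2}.
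\end{equation}
By \eqref{F2}, \eqref{Ibound}, Lemma~\ref{L:pulse}, and $\beta\leq q$, we also have
\begin{equation}\label{Gn}
\|G_0(Z_n,v)\|_2+\|\cR_n\|_{H^1}+\|G_n\|_X\lsm n^Cq^{1+p},\qquad|\cI(Z_n,v)|\lsm q^{2+p}.
\end{equation}
In view of \eqref{gain}, this gives the first bound in \eqref{crude}.

Next we show that $\eps:=v-S$ obeys
\begin{equation}\label{eps}
\|\eps(s)\|_{H^1}\lsm\beta .
\end{equation}
On the family of allowed profiles, the $H^1$ distance is controlled by the $L^2$ distance. As $v$ is trapped, it follows that $\|\eps\|_{H^1}\lsm\beta+\|\eps\|_2$. By \eqref{core} and \eqref{F1},
$$
\partial_s\|\eps\|_2^2\lsm\|\eps\|_2^2+\|\eps\|_{p+2}^{p+2}+\|G\|_2\|\eps\|_2\lsm\beta^2+\|\eps\|_2^2+\|G\|_2\|\eps\|_2 ,
$$
where we used that $\eps$ is bounded in $H^1$. Gronwall's inequality now gives \eqref{eps}, and with it the bound on $[\rho]$. By \eqref{F1} and \eqref{eps},
\begin{equation}\label{subst}
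\int_{\supp Z_n}|F(Z_n+v)-F(Z_n+S)|+|\cN(Z_n,v)-\cN(Z_n,S)|\,dy\lsm q^p\beta .
\end{equation}

We turn to the mass. Define
$$
\cJ(v,Z):=2\Re\bigl(iZ\,\overline{F(v+Z)}\bigr)=-2|v+Z|^p\Im(Z\bar v).
$$
Since $\Re(iz\overline{F(z)})=0$ for all $z$, we have
$$
\sm_n=\int\cJ(v,Z_n)\,dy-2\langle iv,(i\partial_s+\Delta)Z_n\rangle .
$$
The last term is $O(n^{C-N})$ by Lemma~\ref{L:packet}(ii). Using \eqref{subst} and \eqref{gain}, we conclude that
\begin{equation}\label{massint}
[M]=\iint\cJ(S,Z_n)\,dy\,ds+O(n^{-10}b^2).
\end{equation}
In particular $|[M]|\lsm q^{2+p}$. The integral over the whole window is evaluated in Lemma~\ref{L:resonance} below, and this proves \eqref{dM}.

For the energy, write $G_0=G_0(Z_n,v)$. Lemma~\ref{L:laws} gives
$$
\sh_n+\tfrac12\rho_n^{-2}\sm_n=-\langle\cN(Z_n,v),\partial_sZ_n\rangle+\rho_n^{-2}\langle iv,G_0\rangle+\bigl\langle\rho_n^{-2}v-\Delta v-F(v)+G_0,\,i\cR_n\bigr\rangle .
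$$
We have $\rho_n^{-2}S-\Delta S-F(S)=0$. So by \eqref{eps} and \eqref{Gn}, the last term is $O(n^C\beta q^{1+p})$. In the first two terms we may replace $v$ by $S$ with an error of the same size. This follows from \eqref{subst} and the identity
$$
\langle iv,G_0\rangle=\langle iv,F(Z_n)\rangle+\tfrac12\int\cJ(v,Z_n)\,dy .
$$
After the replacement, the two terms add up to exactly $-\partial_s\cI(Z_n,S)$, because $\partial_sS=i\rho_n^{-2}S$. Hence
$$
[H]+\tfrac12\rho_n^{-2}[M]=-[\cI(Z_n,S)]+O(n^{-10}b^2).
$$
Now $\cI(Z_n,S)$ is $O(q^{2+p})$ at all times. At both ends of the window it is $O(e^{-n/2})$, by Lemma~\ref{L:pulse}(iii). This proves \eqref{dH}. Combined with \eqref{Gn}, it also proves the bound on $[E]$ in \eqref{crude}.
\end{proof}

It remains to compute the resonant integral.

\begin{lem}[The four-wave resonance]\label{L:resonance}
In the notation of the preceding proof,
$$
\int_{|s|<n^{-5}}\int_{\R^d}\cJ(S,Z_n)\,dy\,ds=\Gamma b^2|z_n|^{p-2}\Im(z_n\zeta_n)+O(n^{-2}b^2).
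$$
\end{lem}

\begin{proof}
Put $U:=Ks/w$, $Y:=(y-y_n)/w$, and $\Omega:=Kw=n^{10d}$. Then $dy\,ds=w^{d+1}K^{-1}\,dY\,dU$. By \eqref{calib}, we may discard errors of size $n^{-2}q^{p-1}A^3$ in the integral with respect to $dY\,dU$. Where $|U|\geq n^4$ and $Z_n\neq0$, we have $|\cJ|\lsm|S|\lsm e^{-n}$. So we restrict to $|U|\leq n^4$.

Let $\psi_j:=\psi(U/\Omega,Y-2U\omega_j)$. As $|\omega_1|=|\omega_2|=1$ and $|\omega_3|^2=2$, we have $Z_n=B_1e^{-i\Omega U}+B_2e^{-2i\Omega U}$, where
$$
B_1:=A\bigl(e^{i\Omega\omega_1\cdot Y}\psi_1+e^{i\Omega\omega_2\cdot Y}\psi_2\bigr),\qquad B_2:=A\zeta_ne^{i\Omega\omega_3\cdot Y}\psi_3 .
$$
Consider $f(U,Y,\vartheta):=\cJ(S,B_1e^{-i\vartheta}+B_2e^{-2i\vartheta})$. It is $2\pi$-periodic in $\vartheta$ and obeys $|f|+|\partial_Uf|\lsm q^{p+2}$. For each $U$, it is supported in a set of $Y$ of measure $O(n^d)$. Let $f_0(U,Y)$ be its mean in $\vartheta$. One integration by parts in $U$, using a periodic primitive of $f-f_0$, gives
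$$
\iint f(U,Y,\Omega U)\,dY\,dU=\iint f_0\,dY\,dU+O(\Omega^{-1}n^{d+4}q^{p+2}).
$$
The error equals $O(n^{13-6d}q^{p-1}A^3)$, which is acceptable.

With $z=Z/S$ we have $\cJ(S,Z)=-2|S|^{p+2}|1+z|^p\Im z$. This is odd under $z\mapsto\bar z$, so it has mean zero on circles centered at $z=0$. Hence $f_0=0$ wherever $B_1=0$ or $B_2=0$. It follows that $f_0$ is supported in the region $|U|+|Y|\lsm n$, where the packets overlap.

In this region \eqref{frozen} holds and $|z|\lsm A/q\ll1$, so we may expand
$$
|1+z|^p=1+\tfrac p2(z+\bar z)+\tfrac{p(p-2)}8(z^2+\bar z^2)+\tfrac{p^2}4z\bar z+O(|z|^3).
$$
After multiplication by $\Im z$, the only monomials of degree at most three that survive averaging in $\vartheta$ are $z^2\bar z$ and its conjugate. We find
$$
f_0=-\tfrac{p(p+2)}4|S|^{p-2}\Im\bigl(\bar S\,B_1^2\bar B_2\bigr)+O(q^{p-2}A^4).
$$
The integral of the remainder is $O(n^{d+1}q^{p-2}A^4)=O(n^{-2}q^{p-1}A^3)$.

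The function $\psi(\tau,\cdot)$ decays rapidly, uniformly for $|\tau|\leq1$. Thus $\iint|B_1|^2|B_2|\lsm A^3$, and \eqref{frozen} allows us to replace $S$ by $qz_n$. In the product $B_1^2\bar B_2$, the terms $\psi_1^2\bar\psi_3$ and $\psi_2^2\bar\psi_3$ carry the phases $e^{\pm i\Omega(\omega_1-\omega_2)\cdot Y}$. They contribute $O(A^3/\Omega)$ to the integral. The remaining term is $2A^3\bar\zeta_n\psi_1\psi_2\bar\psi_3$, and in it we may replace $\psi$ by $\phi$. Therefore
$$
\iint B_1^2\bar B_2\,dY\,dU=2A^3\bar\zeta_n\Gamma_0+O(n^{-2}A^3),\qquad\Gamma_0:=\iint\prod_{j=1}^3\phi(Y-2U\omega_j)\,dY\,dU .
$$
By rotation invariance, $\Gamma_0$ does not depend on $n$. By Fourier inversion, it is a positive multiple of
$$
\iint g_0(\xi)g_0(\xi')g_0(\xi+\xi')\,\delta(\omega_2\cdot\xi+\omega_1\cdot\xi')\,d\xi\,d\xi'>0 .
$$
The lemma follows, with $\Gamma=\frac{p(p+2)}2\Gamma_0$.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and~\ref{T:infinite}}\label{S:proof}

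We want the variance of the core, its virial momentum $P$, its energy, and its mass deficit to follow the functions
$$
V_0:=V_Q\lambda^2,\qquad P_0:=\tfrac14V_0',\qquad E_0:=\tfrac1{16}V_0'',\qquad m_0:=\tfrac14V_Q\lambda^3\lambda'' .
$$
Direct computation shows that
\begin{equation}\label{targets}
2E_0V_0-P_0^2=V_Qm_0\qquad\text{and}\qquad2\lambda^2E_0'=m_0' .
\end{equation}
Since $\lambda$ is admissible, for small $t$ we have
$$
P_0\sim b,\qquad E_0\sim tE_0'\sim\frac{b^2}{\lambda^2}=\frac{\lambda^2}{t^2},\qquad m_0\sim tm_0'\sim b^2 .
$$
The task of the $n$th pulse is to raise the energy by $\delta_n:=E_0(t_n)-E_0(t_{n+1})\sim E_0(t_n)/n$.

Both theorems will follow from the case of finitely many pulses.

\begin{prop}\label{P:finite}
Let $n_0$ be large. For every $n_1>n_0$ there are controls $(\zeta_k)_{n_0<k\leq n_1}$ and a solution $u\in C([t_{n_1+1},t_{n_0}];\Sigma)$ whose core is trapped on this whole interval. Moreover, $|x_*|\lsm n^{-1/2}\lambda$, uniformly in $n_1$.
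\end{prop}

\begin{proof}
Write $t_*:=t_{n_1+1}$ and, with $\lambda,\lambda',m_0$ evaluated at $t_*$, let
$$
v_*:=\bigl(1-m_0/M(Q)\bigr)^{\frac12}e^{i\frac{\lambda'}{4\lambda}|x|^2}Q_{\lambda,0,0}.
$$
Then $m(v_*)=m_0$. The quantities $V,P,E,\rho$ of $v_*$ equal $V_0,P_0,E_0,\lambda$ up to factors $1+O(b^2)$, and $\|v_*-Q_{\lambda,0,0}\|_{H^1_\lambda}\lsm b$. For each choice of controls $\zeta=(\zeta_k)$, let $u$ be the solution with $u(t_*)=v_*+Z(t_*)$.

\medskip\noindent{\bf Step 1: Choice of the controls.}
Proposition~\ref{P:window} tells us that we should take $\zeta_n$ equal to
\begin{equation}\label{feedback}
\Xi_n:=-i\,\frac{2\rho_n^2\delta_n}{\Gamma b_n^2}\,\frac{\bar z_n}{|z_n|^p}.
\end{equation}
However, $\rho_n$ and $z_n$ depend on all of the controls. We therefore look for a fixed point.

By Proposition~\ref{P:window}, there is $c_0>0$ such that $2c_0\leq|z_n|\leq1/2c_0$ whenever $v$ is trapped at time $t_n^-$. Define
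$$
\Theta_n(\zeta):=\max\Bigl\{c_0|z_n|,\ \frac{c_0}{|z_n|},\ \frac{\rho_n}{4\lambda_n},\ \sup_{t_*\leq t\leq t_n^-}\frac{\lambda(t)}{4\rho(v(t))}\Bigr\},
$$
and set $\Theta_n:=\infty$ if $u$ does not exist up to time $t_n^-$. By continuous dependence and the blowup criterion in $H^1_x$, the function $\Theta_n$ is continuous with values in $[0,\infty]$. Where $\Theta_n\leq1$, the number $\Xi_n$ is continuous in $\zeta$ and satisfies $|\Xi_n|\lsm1/n$.

Let $\chi:[0,\infty]\to[0,1]$ be continuous, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty]$. For $n_0$ large, the map $\zeta\mapsto(\chi(\Theta_n)\Xi_n)_n$ sends the closed unit polydisc continuously into itself. By Brouwer's theorem it has a fixed point, and we use this $\zeta$ from now on.

Suppose that $v$ is trapped on $[t_*,T]$, where $T\leq t_{n_0}$. In Steps~2--4 we improve the bounds of Definition~\ref{D:trapped} on this interval. If $t_n^-\leq T$, then $\Theta_n\leq\frac12$, and so $\zeta_n=\Xi_n$. By \eqref{dM} and \eqref{dH}, across every complete window
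\begin{equation}\label{jumps}
[m]=2\rho_n^2\delta_n+O(n^{-2}b_n^2)\qquad\text{and}\qquad[H]=\delta_n+O(n^{-2}E_0(t_n)).
\end{equation}

\medskip\noindent{\bf Step 2: The energy and the variance.}
We add up the increments \eqref{jumps} and use Proposition~\ref{P:far} between the windows. The errors from that proposition decay geometrically over dyadic intervals as $t\searrow0$. The errors in \eqref{jumps} sum to $O(\sum_{k\geq n}k^{-2}E_0(t_k))=O(E_0(t_n)/n)$. Hence
\begin{equation}\label{energy}
E(v(t))=E_0(t)\bigl(1+O(1/n)\bigr)\qquad\text{outside the windows.}
\end{equation}
The windows contribute little to the time integral of $E$, since \eqref{crude} gives $\int_{W_n}|E-E_0|\,dt\lsm q_n^{2+p}\leq n^{-10}b_n$.

Write $v=Q_{\rho,\theta,x_*}+\eps$ in Lemma~\ref{L:laws}. As $v$ is trapped, we obtain
$$
|P'-4E|\lsm(1+\beta/b)\|G\|_X\qquad\text{and}\qquad|V'-4P|\lsm t\|G\|_X .
$$
The integral of $\|G\|_X$ over $[t/2,t]\cap[t_*,T]$ is $\lsm n^Cbt^{1/d}$. This is the bound obtained in the proof of Proposition~\ref{P:far}, and by \eqref{Gn} and \eqref{gain2} it also covers the $O(n)$ windows in that interval. Since $\beta/b=n^{11d}$, the resulting errors are $O(n^{-10}b)$ in $P$ and $O(n^{-10}\lambda^2)$ in $V$. Integrating twice, we find that on all of $[t_*,T]$,
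\begin{equation}\label{virial}
P=P_0\bigl(1+O(1/n)\bigr)\qquad\text{and}\qquad V=V_0\bigl(1+O(1/n)\bigr).
\end{equation}

Restricting the integral that defines $V$ to $|x|\leq n\lambda$ shows that
$$
V\geq V_Q\rho^2+M(Q)|x_*|^2-O\bigl((n^2\beta+e^{-n})\lambda^2\bigr).
$$
Together with \eqref{virial}, this gives
\begin{equation}\label{upper}
\rho^2\leq\lambda^2\bigl(1+O(1/n)\bigr)\qquad\text{and}\qquad|x_*|\lsm n^{-\frac12}\lambda .
\end{equation}

\medskip\noindent{\bf Step 3: A lower bound on the scale.}
By \eqref{targets}, \eqref{energy}, and \eqref{virial}, outside the windows we have $2EV-P^2=V_Qm_0(1+O(1/n))$. As $P^2\lsm b^2$, Lemma~\ref{L:casimir} implies
\begin{equation}\label{lower}
\frac{\rho^2}{\lambda^2}\geq\frac m{m_0}-O(1/n)\qquad\text{outside the windows.}
\end{equation}
(This is trivial if $m<0$.)

Let $r_n:=m(v(t_n^-))/m_0(t_{n+1})$. By \eqref{lower}, we have $r_n\lsm1$ and $\rho_n^2/\lambda_n^2\geq r_n-O(1/n)$. By \eqref{targets},
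$$
2\lambda_n^2\delta_n=m_0(t_n)-m_0(t_{n+1})+O(n^{-2}b_n^2),
$$
and the left side is positive and of size $b_n^2/n$. So \eqref{jumps} and Proposition~\ref{P:far} show that for $t_n^+\leq t\leq\min\{t_{n-1}^-,T\}$,
$$
m(v(t))\geq r_nm_0(t_{n+1})+r_n\bigl(m_0(t_n)-m_0(t_{n+1})\bigr)-O(n^{-2}b_n^2)=\bigl(r_n-O(n^{-2})\bigr)m_0(t_n).
$$
In particular $r_{n-1}\geq r_n-O(n^{-2})$. Initially $r_{n_1}=1+O(n_1^{-10})$, so summation gives $m\geq m_0(1-O(1/n))$ outside the windows. Combining this with \eqref{upper} and \eqref{lower}, we conclude that
\begin{equation}\label{outside}
\rho=\lambda\bigl(1+O(1/n)\bigr)\quad\text{and}\quad|m|+\rho^2|E|\lsm b^2\qquad\text{outside the windows.}
\end{equation}

\medskip\noindent{\bf Step 4: Closing the bootstrap.}
By \eqref{outside} and \eqref{crude}, at every time in $[t_*,T]$ we have
$$
\rho=\lambda\bigl(1+O(1/n)\bigr)\qquad\text{and}\qquad|m|+\rho^2|E|\lsm q^{2+p}=n^{16d+15}b^2 .
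$$
Lemma~\ref{L:stab} then provides a profile with $\|v-Q_{\rho,\theta,x_*}\|_{H^1_\lambda}\lsm n^{8d+8}b\leq\beta/n$. This profile is within $2\beta$ in $L^2_x$ of the one used in \eqref{upper}. So its center also satisfies $|x_*|\lsm n^{-1/2}\lambda$.

In view of \eqref{virial}, all the inequalities in Definition~\ref{D:trapped} are strict once $n_0$ is large. They are also strict at $t_*$, and a trapped core keeps $u$ bounded in $H^1_x$. By continuity, $u$ exists and $v$ is trapped on all of $[t_*,t_{n_0}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\gamma\in[0,1]$ satisfy $\gamma<\frac d{d+2}(2-\frac1{\nu_*})$. The value $\gamma=1$ is permitted exactly when $\nu_*>\frac d{d-2}$. Choose $\nu_-$ so that the same inequality holds with $\nu_-$ in place of $\nu_*$. By Lemma~\ref{L:pulse}(i),
\begin{equation}\label{Hgamma}
\|Z_k(t)\|_{H^\gamma}\lsm k^Cq_k\lambda_k^{-\gamma}\leq k^Ct_k^{\,c},\qquad c:=\nu_-\bigl(\tfrac{2d}{d+2}-\gamma\bigr)-\tfrac d{d+2}>0 .
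\end{equation}
We take $a$ so large that this is summable in $k$, and also so that $\beta/\lambda\leq n^{11d}t^{\nu_--1}\to0$ as $t\searrow0$.

Let $t_0:=t_{n_0}$ and send $n_1\to\infty$ in Proposition~\ref{P:finite}. Along a subsequence, each control converges. Let $Z=\sum_{k>n_0}Z_k$ be formed with the limiting controls. By \eqref{Hgamma}, the finite sums of pulses converge to $Z$ in $C([0,t_0];H^\gamma_x)$.

The cores at time $t_0$ are bounded in $\Sigma$, and so precompact in $L^2_x$. Passing to a further subsequence, the solutions converge in $L^2_x$ at time $t_0$. For each $t>0$ they are uniformly bounded in $L^{p+2}_{t,x}([t,t_0]\times\R^d)$. Indeed, the cores are bounded in $H^1_x$ there, and $\|Z_k\|_{L^{p+2}_{t,x}}\lsm k^Cq_k$ by Lemma~\ref{L:pulse}(i). The $L^2_x$ stability theory for \eqref{nls} (see \cite{tvz}) now shows that they converge in $C([t,t_0];L^2_x)$ to a solution $u$ on $(0,t_0]$.

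By weak lower semicontinuity, for each $t\in(0,t_0]$ there are parameters with $|\rho/\lambda-1|\leq n^{-1/2}$ and $|x_*|\lsm n^{-1/2}\lambda$ such that
\begin{equation}\label{decomp}
u(t)=Q_{\rho,\theta,x_*}+Z(t)+\eps(t),\qquad\|\eps(t)\|_{H^1_\lambda}\leq\beta,\qquad\|x\eps(t)\|_2\lsm\lambda .
\end{equation}
In particular $\eps(t)\to0$ in $\Sigma$. This gives \eqref{E:main} in $H^\gamma_x$, with $u^*:=Z(0)$.

The core is continuous in $L^2_x$ and locally bounded in $H^1_x$, so $u\in C((0,t_0];H^\gamma_x)$ if $\gamma<1$. If $\gamma=1$, then $\|xZ_k(t)\|_2\lsm k^Cq_k/\lambda_k$ is also summable for $a$ large. Hence $u(t_0)\in\Sigma$, and $u\in C((0,t_0];\Sigma)$ by persistence of regularity.

Finally, the bubble converges weakly to zero, so $M(u)=M(Q)+M(u^*)$. The function $u^*$ is non-zero by Lemma~\ref{L:packet}(i) and the disjointness of the supports. By \eqref{Hgamma}, its mass is less than $\eta$ when $n_0$ is large.
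\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:infinite}]
Let $u$ be the solution just constructed, with $\gamma=0$. For $t\geq1/t_0$, set
$$
(\mathcal Cu)(t,x):=t^{-\frac d2}e^{\frac{i|x|^2}{4t}}\,\overline{u\bigl(\tfrac1t,\tfrac xt\bigr)} .
$$
This is a solution to \eqref{nls} with the same mass. The map $\mathcal C$ also takes free waves to free waves. With $\tau=1/t$ and $J(\tau):=x+2i\tau\nabla$, every function $f$ satisfies
\begin{equation}\label{CJ}
\|(\mathcal Cf)(t)\|_2=\|f(\tau)\|_2\qquad\text{and}\qquad\|\nabla(\mathcal Cf)(t)\|_2=\tfrac12\|J(\tau)f(\tau)\|_2 .
\end{equation}
We apply $\mathcal C$ to the three terms in \eqref{decomp}.

By \eqref{CJ}, the image of $\eps$ tends to zero in $H^1_x$. The image of the bubble is $e^{i|x|^2/4t}Q_{t\rho,-\theta,tx_*}$. Removing the quadratic phase changes it by $O(\lambda(\tau))$ in $H^1_x$.

For the radiation, Lemma~\ref{L:pulse}(i) gives
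$$
\|J(\tau)Z_k(\tau)\|_2\lsm k^Cq_kt_k/\lambda_k\leq k^Ct_k^{\frac d{d+2}},
$$
which is summable for every admissible $\lambda$. Thus $J(\tau)Z(\tau)$ is continuous in $L^2_x$ up to $\tau=0$, where it equals $xu^*$. Since $J(\tau)e^{i\tau\Delta}u^*=e^{i\tau\Delta}(xu^*)$, it follows from \eqref{CJ} that
$$
\mathcal CZ-\mathcal C(e^{i\tau\Delta}u^*)\to0\quad\text{in }H^1_x\text{ as }t\to\infty,
$$
and that $\mathcal C(e^{i\tau\Delta}u^*)=e^{it\Delta}u_+$ for some $u_+\in H^1_x$.

In particular $(\mathcal Cu)(t)\in H^1_x$ for all $t\geq1/t_0$. So $\mathcal Cu$ is a continuous curve in $H^1_x$, and it has the stated asymptotics. The last assertion of the theorem is the case $\lambda(t)=t^{1+\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{banica} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 139--170.

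\bibitem{bw} J. Bourgain and W. Wang, \emph{Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 197--215.

\bibitem{caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics \textbf{10}, Amer. Math. Soc., 2003.

\bibitem{chabert} M. Chabert, \emph{A weakly turbulent solution to the cubic nonlinear harmonic oscillator on $\R^2$ perturbed by a real smooth potential decaying to zero at infinity}, arXiv:2306.11524.

\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

\bibitem{cmm} R. C\^ote, Y. Martel, and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011), 273--302.

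\bibitem{dodson} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

\bibitem{dodson2} B. Dodson, \emph{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, Ann. PDE \textbf{9} (2023); arXiv:2106.02723.

\bibitem{fr} E. Faou and P. Rapha\"el, \emph{On weakly turbulent solutions to the perturbed linear harmonic oscillator}, Amer. J. Math. \textbf{145} (2023).

\bibitem{fmr} G. Fibich, F. Merle, and P. Rapha\"el, \emph{Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation}, Phys. D \textbf{220} (2006), 1--13.

\bibitem{hk} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005), 2815--2828.

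\bibitem{klvz} R. Killip, D. Li, M. Visan, and X. Zhang, \emph{Characterization of minimal-mass blowup solutions to the focusing mass-critical NLS}, SIAM J. Math. Anal. \textbf{41} (2009), 219--236.

\bibitem{ktv} R. Killip, T. Tao, and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{kvz} R. Killip, M. Visan, and X. Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.

\bibitem{kst} J. Krieger, W. Schlag, and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008), 543--615.

\bibitem{kk} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.

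\bibitem{kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{mmr} Y. Martel, F. Merle, and P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{14} (2015), 575--631.

\bibitem{mar-nau} Y. Martel and I. Naumkin, \emph{Non-flat conformal blow-up profiles for the 1D critical nonlinear Schr\"odinger equation}, arXiv:2212.00064.

\bibitem{mar-rap} Y. Martel and P. Rapha\"el, \emph{Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 701--737.

\bibitem{merle90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

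\bibitem{merle93} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. \textbf{69} (1993), 427--454.

\bibitem{mr05} F. Merle and P. Rapha\"el, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. (2) \textbf{161} (2005), 157--222.

\bibitem{mr06} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{19} (2006), 37--90.

\bibitem{mrs} F. Merle, P. Rapha\"el, and J. Szeftel, \emph{The instability of Bourgain--Wang solutions for the $L^2$ critical NLS}, Amer. J. Math. \textbf{135} (2013), 967--1017.

\bibitem{op} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$}, St. Petersburg Math. J. \textbf{25} (2014), 271--294.

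\bibitem{perelman} G. Perelman, \emph{On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation}, Ann. Henri Poincar\'e \textbf{2} (2001), 605--673.

\bibitem{raphael} P. Rapha\"el, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation}, Math. Ann. \textbf{331} (2005), 577--609.

\bibitem{tvz} T. Tao, M. Visan, and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{w83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{w85} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\bibitem{w86} M. I. Weinstein, \emph{On the structure and formation of singularities in solutions to nonlinear dispersive evolution equations}, Comm. Partial Differential Equations \textbf{11} (1986), 545--565.

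\bibitem{yrz} K. Yang, S. Roudenko, and Y. Zhao, \emph{Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions}, Nonlinearity \textbf{31} (2018), 4354--4392.

\bibitem{zhang} L. Zhang, \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2612.14629.

\end{thebibliography}

\end{document}
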